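\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Property}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Chaos from Resonant Tori at Arbitrary Degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a natural Hamiltonian system with analytic potential on the standard torus, or on almost any flat torus, we prove that Poincar\'e's condition for nonintegrability forces positive topological entropy on every high energy level, as soon as it holds in a coupled group of at least three degrees of freedom. No genericity is assumed, and the resonant averages may be degenerate to any order. The result follows from a local criterion for chaos near the resonant tori of a convex integrable Hamiltonian.
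\end{abstract}

\section{Introduction}

We study the motion near the resonant tori of the nearly integrable system
\begin{equation}\label{H}
H(\theta,I)=H_0(I)+\varepsilon P(\theta,I,\varepsilon),
\end{equation}
where $\theta\in\T^d=\R^d/2\pi\Z^d$, $I$ ranges over an open subset of $\R^d$, the functions $H_0$ and $P$ are real analytic, and $\varepsilon>0$ is small. Write $\omega=\partial_IH_0$, and let $P_k(I)$ be the Fourier coefficients of $P(\cdot,I,0)$. The torus $\T^d\times\{I\}$ is resonant when $\langle k,\omega(I)\rangle=0$ for some $k\in\Z^d\setminus\{0\}$.

Poincar\'e (\cite{Poincare}) drew two conclusions from the breakup of such tori. The first is that a few of the closed orbits filling a completely resonant torus survive; see also \cite{BK}. Its quasiperiodic version was obtained by Treshch\"ev (\cite{Treshchev}), by Cong, K\"upper, Li and You (\cite{CKLY}) and by Li and Yi (\cite{LY}) when the resonant average of $P$ has nondegenerate critical points. Qian, Li and Yang (\cite{QLY}) considered averages which become nondegenerate at a higher order in $\varepsilon$, and Cheng (\cite{Cheng}) considered arbitrary perturbations at a simple resonance. Recently Tong, Qin and Li (\cite{TQL}) obtained the number of surviving tori conjectured in \cite{KP}, for most frequencies and any fixed analytic perturbation. So the survival of tori no longer needs a nondegeneracy condition on $P$.

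The second conclusion is nonintegrability. If $H_0$ is nondegenerate and the sets $\{\langle k,\omega\rangle=0,\ P_k\neq0\}$ together form a uniqueness set for analytic functions, then \eqref{H} has no complete set of independent integrals analytic in $(\theta,I,\varepsilon)$ (\cite{Poincare,Kozlov,KT}). This hypothesis asks only that enough Fourier coefficients are nonzero. The conclusion, however, describes no orbit of any single system. The usual ways to produce chaotic orbits need more. Melnikov's method (\cite{Melnikov}) starts from a hyperbolic orbit and a nondegenerate splitting. Whiskered tori have homoclinic orbits (\cite{Eliasson}), but so do those of integrable systems. Variational constructions (\cite{Angenent,Mather,BR}) assume that the minimal connections leave a gap. Such properties are checked in examples or obtained for generic perturbations, as in the work on Arnold diffusion (\cite{KZ,CX,AD}). Thus we ask:
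\begin{itemize}
\item[] \emph{Does the destruction of infinitely many resonances force chaos, however degenerate the perturbation is?}
\end{itemize}

We begin with natural systems,
\begin{equation}\label{nat}
H(\theta,I)=\tfrac12\langle AI,I\rangle+V(\theta),\qquad V=\sum_kV_ke^{i\langle k,\theta\rangle},
\end{equation}
where $A$ is symmetric and positive definite. Call $k$ and $l$ orthogonal if $\langle Al,k\rangle=0$. The \textbf{spectrum} of $V$ is $\{k\neq0:V_k\ne0\}$. Join two of its vectors when they are not orthogonal, and call the connected components \textbf{blocks}. Different blocks span orthogonal subspaces and describe subsystems which do not interact. The \textbf{dimension} of a block is that of its span, and its \textbf{directions} are the lines spanned by its vectors. For \eqref{nat}, Poincar\'e's hypothesis says precisely that the spectrum has infinitely many directions.

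Call $A$ \textbf{admissible} if, for each $l\in\Z^d$, the nonzero values of $|\langle Al,k\rangle|$, $k\in\Z^d$, are at least $e^{-o(|k|)}$ as $k\to\infty$. The identity, all rational matrices and Lebesgue almost all matrices are admissible.

\begin{theorem}\label{main}
Let $A$ be admissible and $V$ real analytic. Suppose that some block of $V$ has dimension at least three and infinitely many directions. Then there are $C,E_0>0$ such that for every $E\geq E_0$:
\begin{itemize}
\item[\bf i)] the topological entropy $h(E)$ of the flow of \eqref{nat} on $\{H=E\}$ satisfies $C^{-1}\le h(E)\le C$;
\item[\bf ii)] for every $N\geq1$, this level contains at least $2^N/N$ closed orbits of period at most $CN$.
\end{itemize}
\end{theorem}

\begin{remark}
The hypothesis concerns only which coefficients $V_k$ vanish. Their sizes and phases are arbitrary, and nothing is assumed about the critical points of $V$ or of its averages. Closed orbits of period at most $CN$ fall into polynomially many homology classes, so some classes contain exponentially many of them. This may be compared with the $d$ orbits that \cite{BK} guarantees for a completely resonant torus.
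\end{remark}

Next we turn to the general system \eqref{H}, with $d\geq3$. For a primitive $l\in\Z^d$, let $[P]_l(x,I)=\sum_{j\in\Z}P_{jl}(I)e^{ijx}$. Consider points $I_n\to I_0$ on a level $\{H_0=c\}$, and pairwise distinct rational planes $\Pi_n\subset\R^d$ containing $l$. Here a plane is a two-dimensional linear subspace. We assume:
\begin{itemize}
\item[\bf (S1).] $\partial_I^2H_0(I_0)$ is positive definite, and $[P]_l(\cdot,I_0)$ is not constant.
\item[\bf (S2).] The distance from the maximum of $[P]_l(\cdot,I_n)$ to its other critical values is bounded below by a positive constant.
\item[\bf (S3).] The integer vectors annihilating $\omega(I_n)$ are exactly those of $g_n=\Pi_n\cap\Z^d$. The maximum of $|P_k(I_n)|$ over $g_n\setminus\Z l$ is positive, and it is attained at a vector $k_n$ with
\[
|\langle\partial_I^2H_0(I_n)l,k_n\rangle|\geq e^{-o(|k_n|)}.
\]
\end{itemize}

\begin{theorem}\label{general}
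Assume {\bf(S1)}, {\bf(S2)} and {\bf(S3)}. For every large $n$ there are $C,\varepsilon_0>0$ with the following property. For all $0<\varepsilon<\varepsilon_0$, the set $\{H=c,\ |I-I_n|\le C\sqrt\varepsilon\}$ contains a compact invariant set of \eqref{H} such that:
\begin{itemize}
\item[\bf i)] its topological entropy is at least $\sqrt\varepsilon/C$;
\item[\bf ii)] for every $N\geq1$, it contains at least $2^N/N$ closed orbits of period at most $CN/\sqrt\varepsilon$.
\end{itemize}
\end{theorem}

\begin{remark}
Condition {\bf(S2)} allows several maxima, each degenerate to any order. It is automatic when $P(\cdot,\cdot,0)$ depends only on the angles.
\end{remark}

\begin{remark}
The proof uses only continuous dependence of $P$ on $\varepsilon$, in a norm of analytic functions. So if preliminary averaging brings \eqref{H} to the form $H_0+\varepsilon^{j}\tilde P$ near $I_0$, the theorem can be applied to $\tilde P$, with $\varepsilon^{j}$ as the small parameter.
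\end{remark}

Theorem \ref{main} can also be read as a rigidity statement.

\begin{cor}\label{cor}
Let $A$ be admissible and $V$ real analytic, and suppose that $\liminf_{E\to\infty}h(E)=0$. Then \eqref{nat} splits into noninteracting subsystems. Each of them has at most two degrees of freedom, or has a potential which is a finite sum of functions of one linear form. In particular, the conclusions of Theorem \ref{main} hold whenever the spectrum is not covered by finitely many planes, for instance when $d\geq3$ and no $V_k$ vanishes.
\end{cor}

\begin{remark}
We do not decide the two remaining cases, namely blocks of dimension two and blocks with finitely many directions. The second includes trigonometric polynomials, whose integrable cases were classified by Kozlov and Treshch\"ev $(\cite{KT})$. Nor do we claim that our invariant sets are hyperbolic.
\end{remark}

The idea is to avoid exponentially small splitting by working where the resonance $l$ crosses a resonance of very high order. The averaged system there is a pendulum, possibly with degenerate equilibria, weakly coupled to a rotator. The speed of the rotator is free, and Plancherel's theorem provides a speed at which the Melnikov function is not too small. Instead of invariant manifolds we use an explicit approximate subsolution of the Hamilton--Jacobi equation, in the spirit of weak KAM theory (\cite{Fathi}). Itineraries are prescribed by minimization, following Mather (\cite{Mather}), with an added penalty which the minimizers avoid, as in \cite{CY}. To return to $d$ degrees of freedom, we show that the Maupertuis metric collapses the fast torus almost to a point. Only $C^0$ estimates of the metric are then needed; compare \cite{ADMM}. Finally, an argument with alternating projections shows that a suitable crossing always exists.

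Section \ref{abstract} proves a theorem on Finsler metrics modelled on a weakly coupled pendulum. Section \ref{reduction} deduces Theorem \ref{general} from it, and Section \ref{spectrum} proves Theorem \ref{main}. Two examples are given in Section \ref{examples}.

\section{Abstract systems}\label{abstract}

Write $z=(u,\varphi)\in\R^2$. We consider a sequence of smooth potentials
\[
W(u,\varphi)=U(u)+F(u,\varphi),\qquad \max U=0,\qquad F=\sum_{\nu\ne0}F_\nu(u)e^{i\nu\varphi},
\]
together with a sequence of positive numbers $\delta\to0$. The index $n$ is suppressed and is always taken large enough. Both $U$ and $F$ are periodic under a lattice $\Gamma$ generated by $(0,\lambda)$ and $(L,\beta)$, with $0\le\beta<\lambda$. Thus $\nu\in2\pi\lambda^{-1}\Z$. Put $p=\sqrt{-2U}$.

We write $a\preceq b$ if $a\le\delta^{-o(1)}b$ as $n\to\infty$, uniformly in all other variables, and $a\asymp b$ if $a\preceq b\preceq a$. Constants $C$ in this section do not depend on $n$.

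\subsection{A general theorem}

Assume that, for some fixed $0<\alpha\le\frac12$:
\begin{itemize}
\item[\bf (A1)] $C^{-1}\le L\le C$, $\lambda\le C$ and $|U|_{C^2}\le C$. The function $p$ has at most $C$ zeros in a period, $U'\ne0$ wherever $0<p\le C^{-1}$, and
\[
|\{u\in[0,L]:p(u)\le s\}|\le Cs^\alpha\quad\text{for all }s>0.
\]
\item[\bf (A2)] $|F|_{C^2}\preceq\delta$.
\item[\bf (A3)] $\int_0^L|F_\nu'|\,du\succeq\delta$ for some $\nu$ with $|\nu|\preceq1$.
\end{itemize}

Let $\varpi:\R^d\to\R^2$ be a linear map with $\varpi(2\pi\Z^d)=\Gamma$, and let $\M=\R^d/(2\pi\Z^d\cap\ker\varpi)$. Then $\M$ covers $\T^d$ with deck group $\Gamma$, and the fibres of $\varpi:\M\to\R^2$ are tori. Finsler metrics are smooth and strongly convex, but need not be reversible.

\begin{definition}\label{model}
Let $E>\max W$ and $\rho=\sqrt{2(E-W)}$. A Finsler metric $\F$ on $\T^d$, lifted to $\M$, is a $\vartheta$-model of $(W,E)$ if the following hold.
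\begin{itemize}
\item[\bf (F1)] $\F(x,\xi)\geq(1-\vartheta)\rho(\varpi x)|\varpi\xi|$ for all $x$ and $\xi$.
\item[\bf (F2)] Given a piecewise $C^1$ plane curve $z$, any point over its beginning can be joined to any point over its end by a curve which projects into the image of $z$ and has length at most $(1+\vartheta)\int\rho\,|dz|+\vartheta$.
\end{itemize}
\end{definition}

\begin{theorem}\label{abs}
Assume {\bf(A1)}, {\bf(A2)} and {\bf(A3)}, and fix a large $n$. There are $E>\max W$, positive numbers $\vartheta,r,C_1$ and a compact set $K\subset\R^2$ with the following property. For every $\vartheta$-model of $(W,E)$, every $N\geq 1$ and every word $\mathbf s\in\{1,2\}^N$, there is a closed geodesic of $\T^d$ with a lift $\gamma_{\mathbf s}:\R\to\M$ such that:
\begin{itemize}
\item[\bf i)] its first period starts over $K$ and consists of $N$ arcs of length at most $C_1$, along each of which $\varphi$ changes by at least $1$;
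\item[\bf ii)] if $\mathbf s\neq\mathbf s'$, the first period of $\varpi\gamma_{\mathbf s}$ contains a point at distance at least $r$ from the whole curve $\varpi\gamma_{\mathbf s'}$;
\item[\bf iii)] two words give the same closed geodesic only if they differ by a cyclic permutation.
\end{itemize}
\end{theorem}

The proof occupies the rest of this section. Set
\begin{equation}\label{scales}
\eta=\delta^{\alpha/10},\quad \eta_1=\delta^{1-\alpha/3},\quad \Phi=\delta^{-1+\alpha/2},\quad \vartheta=\delta^{2-\alpha/4},\quad \kappa=\delta^{1+\alpha^2/20}.
\end{equation}
Since $U\le0$, we have $|U'|^2\le2|U''|_\infty|U|$, so $p$ is uniformly Lipschitz. By {\bf(A1)}, for $0<s\le\eta$ each component of $\{p\le s\}$ contains exactly one zero of $p$. Between two consecutive zeros lies exactly one component $J$ of $\{p>\eta\}$. Moreover,
\begin{equation}\label{T}
T:=\int_0^L\frac{du}{\max(p,\eta_1)}\le\int_0^{1/\eta_1}Ct^{-\alpha}\,dt\preceq\eta_1^{\alpha-1}\le\delta^{\alpha/2}\Phi.
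\end{equation}

\subsection{Choice of the energy}

For $\Omega\neq0$, let $X=(p,\Omega)$ and $f=\Omega^{-1}\partial_u\partial_\varphi^{-1}F$, where $\partial_\varphi^{-1}$ is the primitive with zero mean. On each $J$ choose a primitive $\tau$ of $1/p$. The phase $\sigma=\varphi-\Omega\tau(u)$ is constant along $X$. The Melnikov function of $J$ is the $\lambda$-periodic function
\[
M_J(\sigma)=\int_Jf(u,\sigma+\Omega\tau(u))\,du.
\]

\begin{lemma}\label{energy}
There are $\Omega$ with $|\Omega|\asymp1$ and a component $J_0$ such that $\max_{J_0}p\succeq1$ and $\osc M_{J_0}\succeq\delta$.
\end{lemma}

\begin{proof}
Take $\nu$ from {\bf(A3)}. Then $|\nu|\asymp1$, because $\lambda\le C$. The function $|F_\nu'|$ is $L$-periodic. By {\bf(A2)} and {\bf(A3)}, it is $\succeq\delta$ on a subset of a period of measure $\succeq1$. By {\bf(A1)}, $p\succeq1$ on half of that subset. A period contains at most $C$ components $J$, so one of them, $J_0$, satisfies
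\[
\max_{J_0}p\succeq1,\qquad D:=2\pi\int_{J_0}|F_\nu'|^2p\,du\succeq\delta^2.
\]
Regard $pF_\nu'$ as a function of $\tau\in\tau(J_0)$, extended by zero. Its Fourier transform is
\[
G(\xi)=\int_{J_0}F_\nu'(u)e^{i\xi\tau(u)}\,du.
\]
The $L^1$ norm and the total variation of this function of $\tau$ are at most some $B\preceq\delta$. Hence $|G(\xi)|\le B\min(1,|\xi|^{-1})$. By Plancherel's theorem, $\int|G|^2=D$.

Let $R=\max(2,8B^2/D)\preceq1$. The region outside $R^{-1}\le|\xi|\le R$ contributes at most $4B^2/R\le D/2$ to this integral. So some $\xi$ in that range has $|G(\xi)|^2\geq D/(4R)$. For $\Omega=\xi/\nu$, the coefficient of $e^{i\nu\sigma}$ in $M_{J_0}$ is $G(\xi)/(i\xi)$. Its modulus is $\succeq\delta$.
\end{proof}

Reflecting $\varphi$ if necessary, we assume $\Omega>0$. Take $E=\Omega^2/2$. Then
\[
\rho^2=|X|^2-2F,\qquad \rho\asymp|X|\asymp1,\qquad |f|+|\partial_\varphi f|\preceq\delta.
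\]
In particular $E>\max W$. Write $\hat X=X/|X|$.

\subsection{Homological equation}

Define a $\Gamma$-periodic function $\psi$, with $0\le\psi\preceq\delta$, by
\[
\psi=\frac{M_J(\sigma)-\min M_J}{|J|}\quad(u\in J),\qquad \psi=f+|f|_\infty\quad(p(u)\le\eta).
\]

\begin{lemma}\label{calib}
There is a continuous function $S$ on $\R^2$, which is $C^1$ on each closed strip between consecutive lines $\{p(u)=\eta\}$ and has $\Gamma$-periodic gradient, and there is $\epsilon_0\preceq\delta^{2-\alpha/5}$, such that for every unit vector $v$,
\begin{equation}\label{two}
\frac\rho4|v-\hat X|^2+\frac{p\psi}\rho-\epsilon_0\ \le\ \rho-\langle\nabla S,v\rangle\ \le\ \rho|v-\hat X|^2+\frac{p\psi}\rho+\epsilon_0.
\end{equation}
\end{lemma}

\begin{proof}
Let $w_0=-\Omega^{-1}\partial_\varphi^{-1}F$. Then $\langle X,\nabla w_0\rangle=-pf-F$ and $|\nabla w_0|\preceq\delta$. Next we solve
\begin{equation}\label{hom}
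\langle X,\nabla w\rangle=p(f-\psi).
\end{equation}
Where $p\le\eta$, let $w$ depend only on $u$, with derivative $-|f|_\infty$. Across a strip $J\times\R$, continue $w$ by integrating $(f-\psi)\,du$ along the curves $\sigma=\mathrm{const}$. The total increment is $\min M_J$, whatever $\sigma$ is. So $w$ is again constant on the far side of the strip. This defines a continuous solution of \eqref{hom} with periodic gradient.

In the coordinates $(u,\sigma)$ on $J\times\R$, both derivatives of $w$ are $\preceq\delta$. Also $|\nabla\sigma|\preceq\eta^{-1}$. Hence $|\nabla w|\preceq\delta/\eta$.

Put $S=\Omega\varphi+\int_0^up+w_0+w$ and $Y=\nabla S$. Then
\[
|Y|^2=\rho^2-2p\psi+|Y-X|^2,\qquad |Y-X|+|Y-\rho\hat X|\preceq\delta/\eta.
\]
Now \eqref{two} follows from the identity $2\rho(\rho-\langle Y,v\rangle)=|\rho v-Y|^2+\rho^2-|Y|^2$.
\end{proof}

Only $\partial_uS$ jumps across the exceptional lines, and $\dot u=0$ at almost all times that a Lipschitz curve spends on them. So \eqref{two} may be integrated along any Lipschitz curve, using either one-sided value.

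\subsection{Gates and cost}

Let $u_0$ be a maximum point of $p$ on $J_0$, and let $u_j=u_0+jL$. Normalize the phase on $J_0+jL$ so that $\sigma=\varphi-j\beta$ at $u=u_j$. Then all these intervals have the same Melnikov function. Let $\sigma_*$ be a maximum point of it. By Lemma \ref{energy} and the bound $|M_{J_0}'|\preceq\delta$, we can choose $r\asymp1$ such that
\begin{equation}\label{r}
p\geq r\ \text{ if }|u-u_j|\le2r,\qquad \psi\succeq\delta\ \text{ if also }\operatorname{dist}(\sigma,\sigma_*+\lambda\Z)\le r.
\end{equation}
On these strips $|\nabla\sigma|\preceq1$.

Extend the word $\mathbf s$ periodically to $(s_j)_{j\in\Z}$. Define integers by $m_0=0$ and $m_{j+1}-m_j=s_j\lceil\Phi/\lambda\rceil$, and put $\varphi_j=\sigma_*+m_j\lambda+j\beta$. Thus $\Phi\le\varphi_{j+1}-\varphi_j\le3\Phi$. The $j$-th \textbf{gate} is the interval of phases
\[
G_j=(\sigma_*+m_j\lambda,\ \sigma_*+(m_j+1)\lambda).
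\]
On the line $u=u_j$, it is the segment $\varphi_j<\varphi<\varphi_j+\lambda$. The $j$-th \textbf{barrier} is the closed set
\[
B_j=\{|u-u_j|\le r,\ \sigma\notin G_j\}.
\]
Let $b(z)$ be the distance from $z$ to the complement of $\bigcup_jB_j$. By \eqref{r},
\begin{equation}\label{pay}
p\psi+b\succeq\delta\quad\text{if }|u-u_j|\le r/2\text{ and }\operatorname{dist}(\sigma,\R\setminus G_j)\le r.
\end{equation}
Indeed, either $\sigma$ is within $r$ of an endpoint of $G_j$, or $b\succeq1$.

Fix a $\vartheta$-model $\F$. We regard functions and subsets of the plane as functions and subsets of $\M$, through $\varpi$. The \textbf{cost} of a Lipschitz arc $\gamma$ from $x$ to $x'$ is
\[
\mathcal C(\gamma)=\int(1+b)\F(\gamma,\dot\gamma)\,dt-(1-2\vartheta)\big(S(x')-S(x)\big).
\]
Let $z(s)$ be the projection of $\gamma$, parametrized by Euclidean arclength. By {\bf(F1)},
\[
\mathcal C(\gamma)\geq\int\Big[(1-2\vartheta)\big(\rho-\langle\nabla S,\dot z\rangle\big)+\vartheta\rho+(1-\vartheta)b\rho\Big]ds.
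\]
Since $\epsilon_0\le\vartheta\rho$, Lemma \ref{calib} gives
\begin{equation}\label{low}
\mathcal C(\gamma)\succeq\int\big(|\dot z-\hat X|^2+p\psi+b\big)\,ds.
\end{equation}
The cost is therefore nonnegative, and it is clearly additive. Call an arc \textbf{cheap} if its cost is at most $\kappa$. A \textbf{$j$-anchor} is a point of $\M$ with
\[
u_j<u<u_{j+1},\qquad p(u)\le\eta_1,\qquad \varphi_j+\Phi/3\le\varphi\le\varphi_{j+1}-\Phi/3.
\]
Anchors exist for each $j$, and they lie outside all the strips in \eqref{r}.

\begin{lemma}\label{connect}
Any $j$-anchor can be joined to any $(j+1)$-anchor by an arc of cost at most $\kappa/3$.
\end{lemma}

\begin{proof}
We first build a plane curve along which $\varphi$ increases. From the first anchor, move in one of the directions $(\pm\eta_1,\Omega)$ to the zero of $p$ in the same component of $\{p\le\eta_1\}$. Pass from each zero to the next along the direction field $(\max(p,\eta_1),\Omega)$, until the component containing the second anchor is reached. From its zero, go to that anchor in a direction $(\pm\eta_1,\Omega)$.

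At each zero we may wait, that is, insert a segment $u=\mathrm{const}$. On it $p=0$ and $\dot z=\hat X$. By waits of length at most $\lambda$, we arrange that each $J$ is crossed at a phase which minimizes $M_J$. By \eqref{T} and {\bf(A1)}, all the pieces so far change $\varphi$ by an amount $\preceq\delta^{\alpha/2}\Phi$, which is much less than $\Phi/3$. We can therefore lengthen the wait before $J_0+(j+1)L$ by a multiple of $\lambda$, so that the phase lies in $G_{j+1}$. We can also choose the last wait so that the curve ends at the right value of $\varphi$.

This curve meets no barrier and has length $\preceq\Phi$. We have $\dot z=\hat X$ except on a part of length $\preceq\eta_1^{\alpha-1}$, where $|\dot z-\hat X|\preceq\eta_1$. We have $\psi=0$ where $p>\eta$. Elsewhere $p\,ds\preceq|du|$, and the variation of $u$ there is $\preceq\eta^\alpha$. Lift the curve by {\bf(F2)}. By the upper bound in \eqref{two}, its cost is
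\[
\preceq\eta_1^{1+\alpha}+\delta\eta^\alpha+\vartheta\Phi\preceq\delta^{1+\alpha/3}+\delta^{1+\alpha^2/10}+\delta^{1+\alpha/4}.
\]
This is less than $\kappa/3$ for large $n$.
\end{proof}

\begin{lemma}\label{barrier}
No cheap arc starts in $B_j\cap\{u\le u_j\}$ and ends outside the strip $|u-u_j|<2r$. No cheap arc starts outside this strip and ends in $B_j\cap\{u\geq u_j\}$.
\end{lemma}

\begin{proof}
Take an arc of the first kind, stopped when it first leaves the strip. By \eqref{low}, $Q=\int|\dot z-\hat X|^2ds\preceq\delta$. In the strip the first component of $\hat X$ is at least some $r_1\succeq1$, and $\langle\nabla\sigma,\hat X\rangle=0$. Hence
\[
u(s)-u(0)\geq r_1s-\sqrt{sQ}\geq-\frac Q{4r_1},\qquad |\sigma(s)-\sigma(0)|\preceq\sqrt{sQ}.
\]
The first estimate shows that the arc has length $\preceq1$ and leaves through $u=u_j+2r$. The second then shows that $\sigma$ changes by less than $r$. So the arc crosses $u_j\le u\le u_j+r/2$ inside the region \eqref{pay}. Its cost is $\succeq\delta$ and hence exceeds $\kappa$, a contradiction. For the second statement, apply the same estimates backward from the endpoint.
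\end{proof}

\begin{lemma}\label{anchor}
A cheap arc which goes from $u=u_j$ to $u=u_{j+1}$ and stays between these lines contains a $j$-anchor.
\end{lemma}

\begin{proof}
By Lemma \ref{barrier}, its endpoints lie in the gates. So it has a subarc with $\varphi_j+\Phi/3\le\varphi\le\varphi_{j+1}-\Phi/3$ whose projection has length $\ell\geq\Phi/3$. Suppose that $p>\eta_1$ on this subarc. With $Q\preceq\delta$ as above,
\[
T\geq\int\frac{\dot u}p\,ds\geq\ell\Big(\frac1{\max|X|}-\frac1{\eta_1}\sqrt{\frac Q\ell}\Big).
\]
By \eqref{scales}, $\eta_1^{-1}\sqrt{Q/\ell}\preceq\delta^{\alpha/12}$. Thus $T\succeq\Phi$, contradicting \eqref{T}.
\end{proof}

\subsection{Minimization}

Let $\mathsf T$ be the deck transformation over the vector $(NL,\varphi_N-\varphi_0)\in\Gamma$. It preserves $b$ and changes $S$ by a constant. We minimize the cost of one period among Lipschitz curves $\gamma:\R\to\M$ with $\gamma(t+1)=\mathsf T\gamma(t)$. This is the same as minimizing the length for $(1+b)\F$. By Lemma \ref{connect}, the infimum is at most $N\kappa/3$.

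For such a curve, let $\gamma^j$ be the arc which ends at the first time when $u=u_{j+1}$ and starts at the last earlier time when $u=u_j$. These arcs occur in order, do not overlap, and repeat with period $N$. If the cost of a period is less than $N\kappa$, one of $\gamma^0,\dots,\gamma^{N-1}$ is cheap. By Lemma \ref{anchor}, the curve then meets a fixed compact set. So a minimizer $\gamma=\gamma_{\mathbf s}$ exists, by the Arzel\`a--Ascoli theorem and the lower semicontinuity of length.

Choose an anchor on each cheap $\gamma^j$, periodically in $j$. Let $i<j\le i+N$ be consecutive indices of cheap arcs, and let $\mathcal C_{ij}$ be the cost of $\gamma$ between their anchors. The intermediate arcs are not cheap. On the other hand, this part of $\gamma$ can be replaced by $j-i$ arcs from Lemma \ref{connect}. Therefore
\[
(j-i-1)\kappa\le\mathcal C_{ij}\le(j-i)\kappa/3,
\]
which forces $j=i+1$. Thus $\gamma$ is a succession of cheap arcs, each going from a $j$-anchor to a $(j+1)$-anchor.

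If one of these arcs met a barrier, then its part after or its part before the meeting point would contradict Lemma \ref{barrier}. So $b=0$ in a neighbourhood of $\gamma$. It follows that $\gamma$ locally minimizes the $\F$-length, and hence is a geodesic.

Start the first period at the $0$-anchor. Between consecutive anchors, $\varphi$ grows by an amount between $2\Phi/3$ and $6\Phi$, and the length is at most $\kappa$ plus the modulus of the increment of $S$. This gives {\bf i)}, with $K$ and $C_1$ independent of $\F$, $N$ and $\mathbf s$.

If $\mathbf s\ne\mathbf s'$, then $|m_j-m_j'|\lambda\geq\Phi$ for some $1\le j\le N$. The disc of radius $r$ about a point where $\varpi\gamma_{\mathbf s}$ crosses $u=u_j$ then lies in the $j$-th barrier of $\mathbf s'$. This gives {\bf ii)}.

Finally, $\varpi\gamma_{\mathbf s}$ meets each line $u=u_j$ only in the gate $G_j$. So this curve, up to translation by $\Gamma$, determines the sequence $m_{j+1}-m_j$ up to a shift. This gives {\bf iii)} and proves Theorem \ref{abs}. \qed

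\section{Proof of Theorem \ref{general}}\label{reduction}

\subsection{The averaged system}

Let $A=\partial_I^2H_0(I_n)$. Choose a basis $q_1,q_2$ of $\Pi_n$ which is orthonormal for $A$, with $q_1$ a positive multiple of $l$. Put
\[
\varpi\theta=(u,\varphi)=(\langle q_1,\theta\rangle,\langle q_2,\theta\rangle).
\]
For $k\in g_n$ we have $\langle k,\theta\rangle=\langle Aq_1,k\rangle u+\langle Aq_2,k\rangle\varphi$. The lattice $\Gamma=\varpi(2\pi\Z^d)$ has generators $(0,\lambda)$ and $(L,\beta)$. Here $L=2\pi\langle Al,l\rangle^{-1/2}$, and $2\pi/\lambda$ is the least $A$-distance from $g_n\setminus\Z l$ to the line $\R l$. Thus $\lambda$ is bounded. With $c_n=\max[P]_l(\cdot,I_n)$, define
\[
U=\sum_{k\in\Z l}P_k(I_n)e^{i\langle k,\theta\rangle}-c_n,\qquad F=\sum_{k\in g_n\setminus\Z l}P_k(I_n)e^{i\langle k,\theta\rangle},\qquad \delta=|P_{k_n}(I_n)|.
\]

Condition {\bf(A1)} follows from {\bf(S1)}, {\bf(S2)} and Property \ref{sub} in the appendix.

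By analyticity, $|P_k(I_n)|\le Ce^{-|k|/C}$. The planes are distinct, so $|k_n|\to\infty$, $\delta\to0$ and $|k_n|\le C\log(1/\delta)$. The maximality in {\bf(S3)} gives
\[
|F|_{C^2}\le C\sum_k|k|^2\min(\delta,e^{-|k|/C})\le C\delta\log^{d+2}(1/\delta),
\]
which is {\bf(A2)}.

Take $\nu=\langle Aq_2,k_n\rangle$, so that $0<|\nu|\le C\log(1/\delta)$. The harmonics in $F_\nu$ are those with $k\in k_n+\Z l$. Their frequencies in $u$ differ by multiples of $2\pi/L$. Hence, by {\bf(S3)},
\[
\int_0^L|F_\nu'|\,du\geq L\,|\langle Aq_1,k_n\rangle|\,\delta\geq\delta^{1+o(1)},
\]
which is {\bf(A3)}.

Now fix a large $n$, and take $E,\vartheta,r,C_1,K$ from Theorem \ref{abs}. Write $\omega=\omega(I_n)$. From here on, constants may depend on $n$, but not on $\varepsilon$, $N$ or $\mathbf s$.

\subsection{Collapse of the fast torus}

Outside a small ball about $I_n$, cut off $P$, and interpolate $H_0$ with its quadratic Taylor polynomial at $I_n$. For small $\varepsilon$, this makes $H$ smooth on $\T^d\times\R^d$ and uniformly convex in $I$. We shall see that our orbits stay where $H$ is unchanged.

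Let $\vartheta_1=\frac18\vartheta\min\rho^2$. Since $\langle k,\omega\rangle\ne0$ for $k\notin g_n$, there is a trigonometric polynomial $\chi$ with
\[
|P(\theta,I_n,0)-c_n-W(\varpi\theta)-\langle\omega,\nabla\chi\rangle|\le\vartheta_1.
\]
Put $I_\varepsilon(\theta)=I_n-\varepsilon(E+c_n)\omega/|\omega|^2-\varepsilon\nabla\chi(\theta)$. For $y$ in any fixed bounded set and $\varepsilon$ small, Taylor's formula gives
\begin{equation}\label{taylor}
\Big|\frac{H(\theta,I_\varepsilon+\sqrt\varepsilon y)-c}\varepsilon-\frac{\langle\omega,y\rangle}{\sqrt\varepsilon}-\frac12\langle Ay,y\rangle+\frac12\rho^2\Big|\le2\vartheta_1.
\end{equation}
In particular, $H(\theta,I_\varepsilon)\le c-\varepsilon\rho^2/4$. So
\[
\F(\theta,\xi)=\max\{\langle y,\xi\rangle:H(\theta,I_\varepsilon(\theta)+\sqrt\varepsilon y)\le c\}
\]
is a Finsler metric on $\T^d$. The form $\langle I_\varepsilon,d\theta\rangle$ is closed. By the Maupertuis principle (\cite{Arnold}), the geodesics of $\F$ are therefore the projections of the orbits in $\{H=c\}$, up to parametrization.

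\begin{lemma}\label{collapse}
For all small $\varepsilon$, the metric $\F$ is a $\vartheta$-model of $(W,E)$.
\end{lemma}

\begin{proof}
Let $y=\zeta_1q_1+\zeta_2q_2$ with $|\zeta|\le(1-\vartheta)\rho$. Then $\langle\omega,y\rangle=0$, and \eqref{taylor} shows that $y$ is allowed in the maximum defining $\F$. This proves {\bf(F1)}.

For the upper bound, note that
\[
\F\Big(\theta,\frac\omega{\sqrt\varepsilon}+\xi\Big)\le\sup_{y\in\R^d}\Big[\Big\langle y,\frac\omega{\sqrt\varepsilon}+\xi\Big\rangle-\frac{H(\theta,I_\varepsilon+\sqrt\varepsilon y)-c}\varepsilon\Big].
\]
The bracket is uniformly concave in $y$, and its gradient at $0$ is $\xi+O(\sqrt\varepsilon)$. For bounded $\xi$, its maximum point is therefore bounded, and \eqref{taylor} yields
\begin{equation}\label{up}
\F\Big(\theta,\frac\omega{\sqrt\varepsilon}+\xi\Big)\le\frac12\langle A^{-1}\xi,\xi\rangle+\frac12\rho^2+2\vartheta_1.
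\end{equation}

Parametrize a given plane curve so that $|\dot z|=\rho$, and lift it from the prescribed initial point by
\[
\dot\theta=\omega/\sqrt\varepsilon+\dot uAq_1+\dot\varphi Aq_2.
\]
Then $\varpi\dot\theta=\dot z$, and \eqref{up} gives $\F\le(1+\vartheta)\rho^2$. So the lift has length at most $(1+\vartheta)\int\rho\,|dz|$.

It remains to join any two points $x,x'$ of a fibre, within that fibre, by a curve of length at most $\vartheta$. Fix a small $t_0>0$. By {\bf(S3)}, the linear flow of $\omega$ is minimal on the fibre. Hence, if $\varepsilon$ is small, there is always a $t\in[t_0,2t_0]$ such that $x+t\omega/\sqrt\varepsilon$ lies within $t_0$ of $x'$. So $x'$ is reached in time $t$ with a constant velocity $\omega/\sqrt\varepsilon+\xi$, where $\varpi\xi=0$ and $|\xi|\le1$. By \eqref{up}, this path has length at most $Ct_0$. Choosing $t_0\le\vartheta/C$ proves {\bf(F2)}.
\end{proof}

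\subsection{Localization and entropy}

Theorem \ref{abs} now gives closed orbits $\gamma_{\mathbf s}$ in $\{H=c\}$. Parametrize them by time. By uniform convexity,
\[
\sqrt\varepsilon\,\F(\theta,\dot\theta)=\langle I-I_\varepsilon,\partial_IH\rangle\geq c-H(\theta,I_\varepsilon)+C^{-1}|I-I_\varepsilon|^2\geq C^{-1}\big(\varepsilon+|I-I_\varepsilon|^2\big).
\]
Consider one of the arcs in part {\bf i)} of that theorem. Let $t_*$ be its duration and $\mu$ the minimum of $|I-I_\varepsilon|$ on it. Its length is at most $C_1$, so
\[
t_*\le C/\sqrt\varepsilon,\qquad t_*\mu^2\le C\sqrt\varepsilon.
\]
Since $|\dot I|\le C\varepsilon$, we have $|I-I_n|\le\mu+C\sqrt\varepsilon$ on the arc. Since $\langle q_2,\omega\rangle=0$ and $\varphi$ changes by at least $1$, we also have $1\le Ct_*(\mu+\sqrt\varepsilon)$. If $\mu\geq\sqrt\varepsilon$, it follows that $\mu\le Ct_*\mu^2\le C\sqrt\varepsilon$.

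Thus $|I-I_n|\le C\sqrt\varepsilon$ along all these orbits. In particular they are orbits of the original system \eqref{H}. Their periods are at most $CN/\sqrt\varepsilon$. The closure of their union, over all $N$ and $\mathbf s$, is the required compact invariant set. Part {\bf iii)} of Theorem \ref{abs} gives the count $2^N/N$.

Choose $r_2\in(0,1)$ so that points of $\M$ at distance at most $r_2$ have projections at distance less than $r$. The $2^N$ lifts start in the compact set $\varpi^{-1}K$. So at least $2^N/C$ of them start at mutual distance less than $r_2$. By part {\bf ii)} of Theorem \ref{abs}, any two of these reach distance exactly $r_2$ by the time $CN/\sqrt\varepsilon$. At that moment their distance in $\T^d$ is also $r_2$. Letting $N\to\infty$, we find that the entropy is at least $\sqrt\varepsilon\log2/C$. This proves Theorem \ref{general}. \qed

\section{Proof of Theorem \ref{main}}\label{spectrum}

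The difficulty is the maximality in {\bf(S3)}. A plane through $l$ may contain harmonics which interact with $l$, while its largest harmonic is orthogonal to $l$. The next lemma shows that this cannot happen for every $l$ and almost every plane. Orthogonality refers to $A$, and $\pr_l$ is the orthogonal projection onto $l^\perp$.

\begin{lemma}\label{planes}
Let $\mathcal S$ be a block of dimension at least three with infinitely many directions. Then there are $l\in\mathcal S$ and infinitely many planes $\Pi\ni l$ such that the maximum of $|V_k|$ over $k\in(\Pi\cap\Z^d)\setminus\R l$ is positive and is attained at a vector not orthogonal to $l$.
\end{lemma}

\begin{proof}
We work in the span of $\mathcal S$, which contains no other vector of the spectrum. For a line $D$, let $a(D)$ be the largest $|V_k|$ with $0\ne k\in D\cap\Z^d$, or $0$ if there is no such $k$. Call $D$ spectral if $a(D)>0$. For each $t>0$, only finitely many lines have $a(D)\geq t$.

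Suppose that the lemma fails. Then:
\begin{itemize}
\item[$(*)$] For each $l\in\mathcal S$, every spectral line $D\neq\R l$ outside a certain finite set of planes through $l$ satisfies $a(\pr_lD)\geq a(D)$.
\end{itemize}

\emph{Step 1: $\mathcal S$ is covered by finitely many planes.} Otherwise, let $Y$ be a subspace of least dimension such that $\mathcal S\cap Y$ is not so covered. Then $\dim Y\geq3$. By minimality, $\mathcal S\cap Y$ is not covered by finitely many proper subspaces of $Y$.

Fix $l\in\mathcal S\cap Y$. Infinitely many planes through $l$ contain another spectral line of $Y$. So, by $(*)$, the set $\mathcal L$ of spectral lines in $Y\cap l^\perp$ is infinite. Let $D_\infty$ be an accumulation point of $\mathcal L$.

Take any $l'\in\mathcal S\cap Y$ which is neither parallel nor orthogonal to $l$, and consider the map $R=\pr_l\pr_{l'}$ of $Y\cap l^\perp$. It is the identity on the vectors orthogonal to $l'$. On the line $D'=\R\pr_ll'$, it is multiplication by the squared cosine of the angle between $l$ and $l'$, which lies in $(0,1)$.

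A plane through $l'$ contains only one line of $l^\perp$, and a plane through $l$ contains only one line of $l'^\perp$. Applying $(*)$ twice, we obtain a finite set $\mathcal L_0\subset\mathcal L$ such that
\[
a(RD)\geq a(D)\quad\text{for all }D\in\mathcal L\setminus\mathcal L_0.
\]
A line not fixed by $R$ has an infinite forward orbit, along which $a$ cannot stay bounded below by a positive number. So each line of $\mathcal L$ is either fixed, or lies on the backward orbit of a nonfixed line of $\mathcal L_0$. These finitely many backward orbits converge to $D'$.

Hence $D_\infty$ is orthogonal to $l'$ or equals $D'$. We have shown that
\[
\mathcal S\cap Y\subset l^\perp\cup D_\infty^\perp\cup(D_\infty+\R l).
\]
Each of these three spaces meets $Y$ in a proper subspace, a contradiction.

\emph{Step 2.} Call a plane rich if it contains infinitely many spectral lines. By Step 1, there are only finitely many rich planes. There is at least one, $\Pi_0$, because $\mathcal S$ has infinitely many directions.

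If $\Pi$ is rich and $l\in\mathcal S\setminus\Pi$, then the planes $D+\R l$ with $D\subset\Pi$ are distinct. So $(*)$ shows that $\pr_l\Pi$ is rich.

Since $\mathcal S$ is connected and does not lie in $\Pi_0$, some $l\in\mathcal S\setminus\Pi_0$ is not orthogonal to $\Pi_0$. Let $Y=\Pi_0+\R l$. Then $\Pi_1=\pr_l\Pi_0=Y\cap l^\perp$ is rich and differs from $\Pi_0$. For each $l'\in(\mathcal S\cap\Pi_0)\setminus\Pi_1$, the plane $\pr_{l'}\Pi_1=Y\cap l'^\perp$ is rich as well. These vectors $l'$ have infinitely many directions, so there are infinitely many rich planes. This contradiction proves the lemma.
\end{proof}

Put $\varepsilon=1/(2E)$ and replace $I$ by $I/\sqrt\varepsilon$. The flow of \eqref{nat} on $\{H=E\}$ becomes the flow of $\frac12\langle AI,I\rangle+\varepsilon V$ on the level $\frac12$, run faster by the factor $\varepsilon^{-1/2}$.

Take $l$ and the planes $\Pi_n$ from Lemma \ref{planes}, and replace $l$ by the primitive vector in its direction. Since $d\geq3$, we can choose $I_n$ on the ellipsoid $\langle AI,I\rangle=1$ so that the integer vectors annihilating $AI_n$ are exactly those of $\Pi_n$. Pass to a convergent subsequence.

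The function $[V]_l$ is analytic, nonconstant and independent of $n$, so {\bf(S1)} and {\bf(S2)} hold. Lemma \ref{planes} and the admissibility of $A$ give {\bf(S3)}. Theorem \ref{general} now yields part {\bf ii)} and the lower bound in part {\bf i)}.

The coefficients of the variational equation of \eqref{nat} are bounded independently of $E$. So the time-one map has a Lipschitz constant independent of $E$, which gives the upper bound. This proves Theorem \ref{main}. Corollary \ref{cor} follows, since there are at most $d$ blocks and they span mutually orthogonal subspaces. \qed

\section{Examples}\label{examples}

\begin{example}
Let $d\geq3$, let $A$ be the identity, and take
\[
V(\theta)=\sum_{k\ \mathrm{primitive}}e^{-|k|}\big(4\cos\langle k,\theta\rangle-\cos2\langle k,\theta\rangle\big).
\]
For every primitive $l$,
\[
[V]_l(x)=2e^{-|l|}\big(3-2(1-\cos x)^2\big).
\]
So at every simple resonance the only maximum of the average is degenerate, and the averaged pendulum has no hyperbolic equilibrium. The hyperbolicity condition of \cite{Treshchev} fails at all of them. Nevertheless, Corollary \ref{cor} shows that the entropy is bounded below by a positive constant on all high energy levels.
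\end{example}

\begin{example}
Positive definiteness in Corollary \ref{cor} cannot be weakened to nondegeneracy. Consider
\[
H=I_1I_4+I_2I_5+I_3I_6+V(\theta_1,\theta_2,\theta_3),
\]
where no Fourier coefficient of $V$ on $\T^3$ vanishes. The spectrum is not covered by finitely many planes. But $I_4,I_5,I_6$ are constant, $\theta_1,\theta_2,\theta_3$ move linearly, and the remaining variables are found by two quadratures. The derivative of the flow therefore grows at most polynomially, and every compact invariant set has zero entropy.
\end{example}

\appendix
\section{A Property of Analytic Functions}

\begin{pro}\label{sub}
Let $U_n\to U_0$ in $C^\infty(\T)$, where $U_0$ is analytic and not constant. There are $C,\alpha>0$ such that, for large $n$, the function $U_n$ has at most $C$ critical points and
\[
|\{|U_n-t|\le s\}|\le Cs^\alpha\quad\text{for all }t\in\R,\ s>0.
\]
\end{pro}

\begin{proof}
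Cover the circle by finitely many closed arcs, on each of which $|U_0^{(j)}|\geq2a$ for some $j\geq1$ and $a>0$. For large $n$ we have $|U_n^{(j)}|\geq a$ there. By Rolle's theorem, $U_n'$ has at most $j-1$ zeros on the arc.

If $\{|U_n-t|\le s\}$ has measure $\mu>0$ in the arc, it contains $j+1$ points at mutual distance at least $\mu/(j+1)$. The divided difference of $U_n-t$ at these points equals $U_n^{(j)}(x)/j!$ for some $x$ in the arc. Its modulus is at most $Cs\mu^{-j}$. Hence $\mu\le Cs^{1/j}$. It remains to sum over the arcs.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADMM} M. R. R. Alves, L. Dahinden, M. Meiwes and L. Merlin, $C^0$-robustness of topological entropy for geodesic flows, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{Angenent} S. B. Angenent, A remark on the topological entropy and invariant circles of an area preserving twistmap, in Twist Mappings and Their Applications, IMA Vol. Math. Appl. 44, Springer, 1992.

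\bibitem{Arnold} V. I. Arnold, Mathematical Methods of Classical Mechanics, 2nd ed., Springer, 1989, Section 45.

\bibitem{AD} The Arnold diffusion conjecture for generic analytic Hamiltonian systems with three or more degrees of freedom, preprint, arXiv:2612.36634.

\bibitem{BK} D. Bernstein and A. Katok, Birkhoff periodic orbits for small perturbations of completely integrable Hamiltonian systems with convex Hamiltonians, Invent. Math. 88 (1987).

\bibitem{BR} S. V. Bolotin and P. H. Rabinowitz, A variational construction of chaotic trajectories for a Hamiltonian system on a torus, Boll. Unione Mat. Ital. (8) 1-B (1998).

\bibitem{Cheng} C.-Q. Cheng, Birkhoff--Kolmogorov--Arnold--Moser tori in convex Hamiltonian systems, Comm. Math. Phys. 177 (1996).

\bibitem{CX} C.-Q. Cheng and J. Xue, Arnold diffusion for nearly integrable Hamiltonian systems, Sci. China Math. 66 (2023).

\bibitem{CY} C.-Q. Cheng and J. Yan, Existence of diffusion orbits in a priori unstable Hamiltonian systems, J. Differential Geom. 67 (2004).

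\bibitem{CKLY} F. Cong, T. K\"upper, Y. Li and J. You, KAM-type theorem on resonant surfaces for nearly integrable Hamiltonian systems, J. Nonlinear Sci. 10 (2000).

\bibitem{Eliasson} L. H. Eliasson, Biasymptotic solutions of perturbed integrable Hamiltonian systems, Bol. Soc. Brasil. Mat. 25 (1994).

\bibitem{Fathi} A. Fathi, Weak KAM Theorem in Lagrangian Dynamics, lecture notes, 2008.

\bibitem{KZ} V. Kaloshin and K. Zhang, Arnold Diffusion for Smooth Systems of Two and a Half Degrees of Freedom, Ann. of Math. Stud. 208, Princeton University Press, 2020.

\bibitem{KP} T. Kappeler and J. P\"oschel, KdV \& KAM, Springer, 2003.

\bibitem{Kozlov} V. V. Kozlov, Symmetries, Topology and Resonances in Hamiltonian Mechanics, Springer, 1996.

\bibitem{KT} V. V. Kozlov and D. V. Treshch\"ev, On the integrability of Hamiltonian systems with toral position space, Math. USSR-Sb. 63 (1989).

\bibitem{LY} Y. Li and Y. Yi, A quasi-periodic Poincar\'e's theorem, Math. Ann. 326 (2003).

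\bibitem{Mather} J. N. Mather, Variational construction of connecting orbits, Ann. Inst. Fourier 43 (1993).

\bibitem{Melnikov} V. K. Melnikov, On the stability of the center for time periodic perturbations, Trans. Moscow Math. Soc. 12 (1963).

\bibitem{Poincare} H. Poincar\'e, Les M\'ethodes Nouvelles de la M\'ecanique C\'eleste, vol. I, Gauthier-Villars, 1892.

\bibitem{QLY} W. Qian, Y. Li and X. Yang, Quasiperiodic Poincar\'e persistence at high degeneracy, arXiv preprint, 2021.

\bibitem{TQL} Z. Tong, Y. Qin and Y. Li, Proof of the Poincar\'e resonance conjecture, preprint, arXiv:2612.28524.

\bibitem{Treshchev} D. V. Treshch\"ev, The mechanism of destruction of resonance tori of Hamiltonian systems, Math. USSR-Sb. 68 (1991).

\end{thebibliography}

\end{document}
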